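\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{res}{Main result}
\newtheorem*{plan}{Plan}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Alt}{Alt}

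\title{On the optimal spectral gap for volume preserving diffeomorphisms of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $M$ be a closed connected manifold of dimension $d\ge2$ with a smooth volume. For all $k\ge2$ and $\varepsilon>0$ we construct an open set of $k$-tuples of smooth volume preserving diffeomorphisms whose adjacency operator has norm at most $2\sqrt{2k-1}+\varepsilon$ on mean zero functions. The constant $2\sqrt{2k-1}$ is the best possible, and the same tuples satisfy the bound on every power $M^m$. More generally, the regular representation of the free group is a strong limit of Koopman representations of smooth actions on $M$, uniformly over operator coefficients. For $d=1$ there is no spectral gap.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $d$, and $\mu$ a probability measure on $M$ with smooth positive density. Given $\mu$-preserving diffeomorphisms $h=(h_1,\dots,h_k)$, we study the operator
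\begin{equation}\label{eq:A}
A_hf=\sum_{i=1}^k\big(f\circ h_i+f\circ h_i^{-1}\big)
\end{equation}
on the space $L^2_0(M)$ of square integrable functions of mean zero. If an incompressible fluid is stirred by applying at each step one of the maps $h_i^{\pm1}$, chosen at random, then the expectation of a passive scalar evolves by $A_h/2k$. The norm of $A_h$ measures how fast this expectation becomes constant, at all length scales simultaneously.

There is a universal limit to this speed. For any measure preserving maps,
\begin{equation}\label{eq:AB}
\|A_h\|_{L^2_0}\ge 2\sqrt{2k-1},
\end{equation}
see \cite{PP} or Remark \ref{rem:final}. The right hand side is the norm of the adjacency operator of the $2k$-regular tree \cite{Kes}, and is known as the Ramanujan bound. For finite graphs, Alon's conjecture that this bound is asymptotically attained by random regular graphs was proved by Friedman \cite{Fri}. Bordenave and Collins \cite{BC} extended this to all polynomials in random permutations, that is, to strong convergence in the sense of \cite{HT}; see the survey \cite{vH}. The problem considered here is whether \eqref{eq:AB} is sharp for smooth maps of a given manifold.

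To our knowledge, the answer was known only on spaces with an algebraic structure. Lubotzky, Phillips and Sarnak \cite{LPS} found rotations of $S^2$ with equality in \eqref{eq:AB}, for special values of $k$, using Deligne's theorem. Affine actions on tori and nilmanifolds can be treated by harmonic analysis \cite{BGu}. Dense groups of rotations of $S^2$ with algebraic entries have a spectral gap \cite{BG}, while the corresponding question for random rotations, studied in \cite{GJS}, is open.

On general manifolds, DeWitt and Dolgopyat \cite{DD} and DeWitt, Dolgopyat and Zhang \cite{DDZ} have recently obtained spectral gaps under a hypothesis of expansion on average. These results do not give the optimal size of the gap. The amplification method of \cite{JMRW} improves a given gap to a norm of order $k^{1/2+o(1)}$ by passing to a large number $k$ of words in the generators. It gives neither the sharp constant nor a statement for fixed $k$.

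We show that \eqref{eq:AB} is sharp on every manifold of dimension at least two.

\begin{res}
Let $d\ge2$, $k\ge2$ and $\varepsilon>0$. There is a nonempty open set of $k$-tuples $h$ of $C^\infty$ volume preserving diffeomorphisms of $M$, isotopic to the identity, such that
\[
\|A_h\|_{L^2_0(M^m)}\le 2\sqrt{2k-1}+\varepsilon\qquad\text{for every }m\ge1,
\]
where $h$ acts diagonally on $M^m$. Moreover, there are smooth volume preserving actions of the free group $\F_k$ on $M$ whose representations on $L^2_0(M)$ converge strongly to the regular representation.
\end{res}

The precise statement is Theorem \ref{thm:main}. We make some comments on it.

\begin{itemize}
\item[i)] Nothing is assumed on the topology of $M$, which need not be orientable. The $h_i$ are time one maps of smooth, time dependent, divergence free vector fields, so they are admissible stirring protocols. Hyperbolic toral automorphisms are not of this type.

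\item[ii)] The operator on $M^m$ describes $m$ particles carried by the same flow, and the bound does not depend on $m$. For $m\ge2$ there is no analogue for isometries, which preserve the distance between two particles. In particular, on $S^2$ the statement is not covered by \cite{LPS}.

\item[iii)] The proof transplants a linear action from the torus to $M$ by cutting and pasting, and then smooths out the cuts. Approximation in measure by diffeomorphisms is classical \cite{AK}, but it does not control operator norms, since a function may concentrate where the maps have been changed. We show that norms are nearly preserved if every orbit visits that region rarely. We then arrange that the visits lie on at most $d$ geodesics of the Cayley tree, although smoothing a cut moves some points by a distance of order one.

\item[iv)] We do not reach $\varepsilon=0$, and we make no claim about typical tuples or about isometries.
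\end{itemize}

Several ingredients are adapted from other settings. The estimate on the torus is a perturbative form of the argument that amenable actions give representations weakly contained in the regular one \cite{Kuh,BO}. Putting hypersurfaces in general position with respect to all orbits is familiar from the small boundary property \cite{Lin}; here it has to be done for relations with one dimensional fibres. The factorization of discontinuous maps uses the commutator tricks of Barrington \cite{Bar} and Epstein \cite{Eps}.

\begin{plan}
Section \ref{sec:prel} contains the perturbation lemma and the model on the torus, and states two geometric propositions. The main result is deduced from them in Section \ref{sec:main}. The two propositions are proved in Section \ref{sec:geom}. Section \ref{sec:one} concerns the circle.
\end{plan}

\section{Preliminaries}\label{sec:prel}

The integers $d\ge2$ and $k\ge2$ are fixed until Section \ref{sec:one}.

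\subsection{Notation and a perturbation lemma}

Let $\F=\F_k$ be the free group on $s_1,\dots,s_k$, let $B_r$ be the set of its elements of length at most $r$, and let $\lambda$ be the left regular representation. The Cayley tree has an edge with label $i$ from $w$ to $s_iw$. A tuple $h$ of measure preserving bijections of a probability space defines an action $w\mapsto h_w$ and a representation $\pi_h(w)f=f\circ h_w^{-1}$ on $L^2$. Its restriction to $L^2_0$ is $\pi_h^0$. Products of tuples are taken componentwise.

A \emph{polynomial of degree at most $r$} is a sum $p=\sum_{w\in B_r}a_w\otimes w$, where the $a_w$ are bounded operators on some Hilbert space $\cH$. For a unitary representation $\pi$ we put $\pi(p)=\sum_w a_w\otimes\pi(w)$. We have
\begin{equation}\label{eq:fell}
\|a_w\|\le\|\lambda(p)\|,\qquad \|(\pi\otimes\lambda)(p)\|=\|\lambda(p)\|.
\end{equation}
The first relation holds because $a_w$ is a matrix entry of $\lambda(p)$, and the second is Fell's absorption principle \cite{BO}. Define
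\[
\kappa_r(h)=\sup\big\{\|\pi_h^0(p)\| : \deg p\le r,\ \|\lambda(p)\|\le1\big\}\ge1,
\]
where the supremum is also over $\cH$.

\begin{lemma}\label{lem:sparse}
For all $r\ge1$ and $\varepsilon>0$ there is an integer $R=R(r,\varepsilon)\ge1$ with the following property. Let $g,h$ be tuples of measure preserving bijections of a probability space which coincide outside a measurable set $W$. If
\begin{equation}\label{eq:sparse}
\#\{w\in B_R: h_wx\in W\}\le 3dR\qquad\text{for a.e. }x,
\end{equation}
then $\kappa_r(h)\le(1+\varepsilon)\kappa_r(g)$.
\end{lemma}

\begin{proof}
Let $R=rn$, with $n\ge2$ to be chosen, and $b=\#B_r$. Take $p$ of degree at most $r$ with $\|\lambda(p)\|\le1$. Replacing $p$ by $\left(\begin{smallmatrix}0&p\\p^*&0\end{smallmatrix}\right)$, we may assume that it is self-adjoint. Put $S=\pi_h(p)$, $T=\pi_g(p)$ and $E=S-T$. These operators preserve $\cH\otimes L^2_0$, and $\|E\|\le2b$.

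Let $\chi$ be the indicator of $W'=\{x: h_wx\in W\text{ for some }w\in B_r\}$. If $x\notin W'$, then $h_wx=g_wx$ for all $w\in B_r$, by induction on the length of $w$. Hence $E=\chi E$, and by self-adjointness $E=\chi E\chi$.

For $j<n$, the polynomial $p^j$ has degree at most $R-r$, and its coefficients have norm at most $1$ by \eqref{eq:fell}. By \eqref{eq:sparse}, for a.e.\ $x$ at most $N=3bdR$ elements $w\in B_{R-r}$ satisfy $h_wx\in W'$. The Cauchy--Schwarz inequality and the invariance of the measure give
\[
|\langle\chi S^j\chi f,f'\rangle|\le\sum_{w\in B_{R-r}}\int\chi(x)\,\chi(h_w^{-1}x)\,|f(h_w^{-1}x)|\,|f'(x)|\le N\|f\|\|f'\|.
\]
Thus $\|ES^jE\|\le4b^2N$. Two applications of the telescoping identity yield
\[
S^n=T^n+\sum_{i+l=n-1}T^iET^l+\sum_{i+j+l=n-2}T^iES^jET^l.
\]
On $\cH\otimes L^2_0$ we have $\|T\|\le\kappa_r(g)$, and so
\[
\|\pi_h^0(p)\|^n\le\kappa_r(g)^n\big(1+2bn+12b^3drn^3\big).
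\]
For large $n$ the last factor is at most $(1+\varepsilon)^n$.
\end{proof}

For a closed connected manifold $Y$ with a smooth volume, $\cD(Y)$ denotes the group of volume preserving $C^\infty$ diffeomorphisms isotopic to the identity. With the $C^\infty$ topology it is a Polish group. The spaces $\R^d$ and $\T^d=\R^d/\Z^d$ carry Lebesgue measure.

A \emph{cube} is the image of $[0,1]^d$ under a smooth embedding of a neighbourhood of $[0,1]^d$. A smooth embedding between open subsets of $M$, $\T^d$ or $\R^d$ is \emph{admissible} if it preserves volume and, in case $M$ is orientable, also orientation; we fix orientations once and for all. We need four standard facts.

\begin{lemma}\label{lem:moser}
\begin{itemize}
\item[a)] Two cubes of equal volume are mapped onto each other by an admissible diffeomorphism between neighbourhoods of them.
\item[b)] Let $K_1,\dots,K_n\subset M$ be disjoint cubes, and $f_j$ admissible embeddings into $M$ of neighbourhoods of $K_j$, with the $f_j(K_j)$ disjoint. Then some volume preserving diffeomorphism of $M$ equals $f_j$ on $K_j$ for every $j$.
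\item[c)] Let $K\subset M$ be a cube and $K'$ a compact subset of its interior. For $\psi\in\cD(M)$ close to $\id$ there is $\psi'\in\cD(M)$, supported in a fixed compact subset of the interior of $K$, with $\psi'=\psi$ on $K'$ and $\psi'\to\id$ as $\psi\to\id$.
\item[d)] Every $\varphi\in\cD(Y)$ is the time one map of a smooth time dependent divergence free field. The field can be chosen to tend to $0$ in $C^\infty$ as $\varphi\to\id$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $\varrho$ be the density of the volume in the parametrization of a cube, and let $\varrho_j(x_1,\dots,x_j)$ be its integral over the remaining variables in $[0,1]^{d-j}$. Knothe's map \cite{Kno}, with components
\[
\frac{1}{\varrho_{j-1}(x_1,\dots,x_{j-1})}\int_0^{x_j}\varrho_j(x_1,\dots,x_{j-1},t)\,dt,
\]
is a bijection of $[0,1]^d$. It is smooth near $[0,1]^d$, with Jacobian $\varrho/\varrho_0$. So every cube has a parametrization with constant Jacobian, whose orientation can be changed by a reflection.

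b) Enlarge the cubes slightly to smooth closed balls. The disc theorem \cite{Pal} gives a diffeomorphism $\Phi$ equal to $f_j$ on these balls. The density $\Phi^*\mu-\mu$ has integral zero, and has compact support in the complement of slightly smaller balls. This complement is connected because $d\ge2$, so Moser's argument \cite{Mos} corrects $\Phi$ there.

c) In the coordinates of a), take $\id+\chi(\psi-\id)$, where $\chi$ is a cutoff equal to $1$ near a smaller box containing $K'$. Correct its Jacobian by Moser's argument in the connected shell between the two boxes.

d) Apply Moser's argument to an isotopy from $\id$ to $\varphi$. When $\varphi$ is close to $\id$, use the isotopy along short geodesics.
\end{proof}

\subsection{Construction of a stable model on the torus}

The commutator subgroup of $SL_2(\Z)$ is free of rank two, so we may regard $\F$ as a subgroup of it. Identify $\R^d$ with the space of real binary forms of degree $d-1$, and let $(\rho(w)\xi)(u)=\xi(w^{-1}u)$. This defines a homomorphism $\rho:SL_2(\Z)\to SL_d(\Z)$. Let $v_i$ be the automorphism of $\T^d$ given by the inverse transpose of $\rho(s_i)$. Each $v_i$ is a product of commutators in $SL_d(\Z)$, and the characters $e_\xi(x)=e^{2\pi \mathrm{i}\xi\cdot x}$ satisfy $\pi_v(w)e_\xi=e_{\rho(w)\xi}$.

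The next lemma expresses the amenability of the action of $\F$ on directions.

\begin{lemma}\label{lem:reiter}
For every $\eta>0$ there is a smooth map $m=(m_w)_{w\in\F}$ from $\R^d\setminus\{0\}$ to the unit sphere of $\ell^2(\F)$, homogeneous of degree zero and with finitely many nonzero components, such that
\[
\|m(\rho(s_i)\xi)-\lambda(s_i)m(\xi)\|\le\eta\qquad\text{for all }\xi\text{ and }i.
\]
\end{lemma}

\begin{proof}
Let $\Hy$ be the hyperbolic upper half plane, $\overline\Hy$ its closure in the Riemann sphere, and $o\in\Hy$. For $y\in\Hy$, let $P_y$ be the probability measure on $\F$ proportional to $e^{-3\dist(y,wo)}$. These weights are summable because $\F$ is discrete. We have $P_{wy}=\lambda(w)P_y$ and $\|P_y-P_{y'}\|_1\le6\dist(y,y')$.

For $z\in\overline\Hy$, let $\gamma_{o,z}$ be the unit speed geodesic from $o$ to $z$, stopped if it reaches $z$. Put
\[
Q_z=\frac1L\int_0^LP_{\gamma_{o,z}(t)}\,dt,
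\]
which is continuous in $z$. Let $o'\in\Hy$ and $a=\dist(o,o')$. There is $c\in[-a,a]$ such that
\[
\dist\big(\gamma_{o,z}(t),\gamma_{o',z}(t+c)\big)\le C(a)e^{-t}\qquad\text{for }t\ge a.
\]
Indeed, for $z\in\Hy$ take $c=\dist(o',z)-\dist(o,z)$. The two points are then at the same distance $\tau$ from $z$, and the hyperbolic sine of half their distance is proportional to $\sinh\tau$. The case of a boundary point follows by a limit. Taking $o'=s_io$ we get $\|Q_{s_iz}-\lambda(s_i)Q_z\|_1\le C/L$, uniformly in $z$.

A nonzero form $\xi$ has $d-1$ roots in the Riemann sphere, counted with multiplicity. Reflect those in the lower half plane into $\overline\Hy$. The resulting unordered tuple is continuous and equivariant in $\xi$. Average $Q_z$ over it and take the square root. Since $\|\sqrt P-\sqrt{P'}\|_2^2\le\|P-P'\|_1$, for large $L$ this gives a continuous homogeneous map into the unit sphere with error at most $\eta/2$. It remains to approximate it uniformly on $\{|\xi|=1\}$ by a smooth map with finitely many components, and to normalize.
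\end{proof}

\begin{proposition}\label{prop:model}
For all $r\ge1$ and $\varepsilon>0$ there is an open neighbourhood $\cU$ of $\id$ in $\cD(\T^d)$ such that $\kappa_r(\varphi v)\le1+\varepsilon$ for every $\varphi\in\cU^k$.
\end{proposition}

\begin{proof}
Take $m$ as in Lemma \ref{lem:reiter}, and let $m_w(D)$ be the Fourier multiplier on $L^2_0(\T^d)$ with symbol $m_w$. Then $Jf=\sum_wm_w(D)f\otimes\delta_w$ is an isometry from $L^2_0$ to $L^2_0\otimes\ell^2(\F)$. Evaluating on characters gives
\[
\big\|J\pi_v^0(s_i)-(\pi_v^0(s_i)\otimes\lambda(s_i))J\big\|\le\eta.
\]
If $X$ is a smooth divergence free field, the commutator $[m_w(D),X\cdot\nabla]$ has Fourier matrix
\[
2\pi \mathrm{i}\,\big(m_w(\xi')-m_w(\xi)\big)\,\xi\cdot\hat X(\xi'-\xi).
\]
By homogeneity, $|m_w(\xi')-m_w(\xi)|\,|\xi|\le C|\xi'-\xi|$, so its norm is at most $C\sum_\zeta|\zeta||\hat X(\zeta)|$. Integrate along the flow given by Lemma \ref{lem:moser} d). It follows that the commutator of $m_w(D)$ with the operator $f\mapsto f\circ\varphi_i^{-1}$ tends to zero in norm as $\varphi_i\to\id$.

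Only finitely many $m_w$ are nonzero. Hence, for $\varphi$ close to the identity, $\pi=\pi^0_{\varphi v}$ satisfies
\[
\|J\pi(w)-(\pi(w)\otimes\lambda(w))J\|\le2r\eta\qquad\text{for }w\in B_r.
\]
By \eqref{eq:fell}, $\|\pi(p)\|\le(1+2r\eta\,\#B_r)\|\lambda(p)\|$ whenever $\deg p\le r$. Choose $\eta$ small.
\end{proof}

\subsection{Piecewise smooth maps, twists and pseudo-orbits}\label{sec:ps}

In the following definition, sets and maps are considered up to null sets.

\begin{definition}
A subset of $M$ or $\T^d$ is \emph{elementary} if it belongs to the Boolean algebra generated by the cubes. An injective map $f$ on an elementary set $A$ is \emph{piecewise smooth} if $A$ is a finite union of elementary sets $A_j$ such that $f=f_j$ on $A_j$, where $f_j$ is an admissible embedding of a neighbourhood of a cube $K_j\supset A_j$. The $f_j$ are the \emph{branches} of $f$. We write $\bar f$ for the union of their graphs over the $K_j$.
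\end{definition}

Thus $\bar f$ is a compact relation containing almost all of the graph of $f$. It depends on a choice of branches, which we fix. By subdividing cubes one sees that piecewise smooth maps send elementary sets to elementary sets, and are closed under composition and inversion. Let $\cG$ be the group of piecewise smooth bijections of $M$. It contains $\cD(M)$, and its elements preserve $\mu$.

\begin{lemma}\label{lem:theta}
There are finite tilings of $\T^d$ by boxes $Q_j$ and of $M$ by cubes $K_j$, and a piecewise smooth bijection $\Theta:\T^d\to M$ whose branches map $Q_j$ onto $K_j$.
\end{lemma}

\begin{proof}
Take a smooth triangulation of $M$ \cite{Whi}. In barycentric coordinates, a simplex is tiled by the sets $\{t_i=\max_lt_l\}$. Each of them is a cube, with coordinates $t_l/t_i$, $l\neq i$. Cut $[0,1]^d$ into slabs with the same volumes as these cubes and apply Lemma \ref{lem:moser} a). Then subdivide the slabs into boxes which embed in $\T^d$.
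\end{proof}

\begin{definition}
Use cylindrical coordinates $(\varrho,\theta,y)$ on $\R^2\times\R^{d-2}$. Let $O\subset\{\varrho>0\}$ be open and invariant under rotations in $\theta$, and identify it with a subset of $M$ by a volume preserving embedding. A \emph{twist} is a map equal to
\[
(\varrho,\theta,y)\mapsto(\varrho,\theta+\alpha(\varrho,y),y)
\]
on $O$ and to the identity elsewhere, where $\alpha$ has compact support in $O$. It is \emph{smooth} if $\alpha$ is smooth. It is \emph{sharp} if $\alpha$ is a constant multiple of the indicator of a closed box $P$ in the variables $(\varrho,y)$.
\end{definition}

Smooth twists belong to $\cD(M)$ and sharp twists to $\cG$. When a sharp twist is smoothed, each point stays on its own circle. This is the reason for the first geometric proposition.

\begin{proposition}\label{prop:factor}
Every element of the commutator subgroup $[\cG,\cG]$ is a finite product of sharp twists.
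\end{proposition}

The second one concerns limits of orbits. A \emph{wall} in a $d$-manifold is a finite union of sets $u(C)$, where $C\subset\R^{d-1}$ is compact and $u$ is smooth near $C$. Let $Y$ be $M$ or $\T^d$. A \emph{star} is a point $(y_1,\dots,y_k,y_1',\dots,y_k')$ of $Y^{2k}$. It has one entry for each outgoing edge and each incoming edge at a vertex of the Cayley tree.

\begin{definition}\label{def:star}
A \emph{star system} is a pair of compact sets $\cS_c\subset\cS\subset Y^{2k}$ with the following property. For each of the $2k$ positions there are a wall $\Sigma$, finitely many smooth maps $F_j$ from open subsets of $Y$ to $Y^{2k}$, and finitely many smooth maps $G_j$ from open subsets of $Y\times\R$ to $Y^{2k}$, such that, if $y$ is the entry of a star in that position:
\begin{itemize}
\item[(S1)] a star in $\cS\setminus\cS_c$ equals $F_j(y)$ for some $j$;
\item[(S2)] a star in $\cS_c$ has $y\in\Sigma$, and equals $G_j(y,\theta)$ for some $j$ and $\theta$.
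\end{itemize}
Given $\varphi\in\cD(Y)^k$, a \emph{pseudo-orbit on $B_R$} is a family of stars in $\cS$, indexed by $w\in B_R$, with
\begin{equation}\label{eq:po}
y_i'(s_iw)=\varphi_i\big(y_i(w)\big)\qquad\text{whenever }w,s_iw\in B_R.
\end{equation}
A vertex $w$ is a \emph{contact} if its star lies in $\cS_c$.
\end{definition}

\begin{proposition}\label{prop:generic}
Fix a star system and $R\ge1$. There are $\varphi\in\cD(Y)^k$ arbitrarily close to the identity, with each $\varphi_i$ a product of commutators in $\cD(Y)$, for which every pseudo-orbit on $B_R$ has at most $dR+1$ contacts.
\end{proposition}

\section{Precise statement and proof of the main result}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $d\ge2$ with a smooth positive probability density, and let $k\ge2$.
\begin{itemize}
\item[i)] For all $r\ge1$ and $\varepsilon>0$ there is a nonempty open set of $h\in\cD(M)^k$ such that
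\[
\Big\|\sum_{w\in B_r}a_w\otimes\pi_h^0(w)\Big\|\le(1+\varepsilon)\Big\|\sum_{w\in B_r}a_w\otimes\lambda(w)\Big\|
\]
for all bounded operators $a_w$ on any Hilbert space.
\item[ii)] For $h$ in a residual subset of $\cD(M)^k$, every polynomial satisfies $\|\pi_h^0(p)\|\ge\|\lambda(p)\|$.
\end{itemize}
Consequently, there are $h^{(n)}\in\cD(M)^k$ with $\|\pi^0_{h^{(n)}}(p)\|\to\|\lambda(p)\|$ for every polynomial $p$.
\end{theorem}

\begin{proof}
Fix $r$. Call a tuple $g\in\cG^k$ \emph{$C$-stable} if $\kappa_r(g\psi)\le C$ for all $\psi$ in an open neighbourhood of the identity in $\cD(M)^k$. We first find a stable tuple made of sharp twists, and then smooth the twists one at a time. Stability leaves room to put the tuple in general position before each smoothing, so that Lemma \ref{lem:sparse} applies.

\medskip\noindent\emph{Step 1. For every $\eta>0$ there is a $(1+\eta)^2$-stable tuple whose entries are products of sharp twists.}

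Take $R=R(r,\eta)$ from Lemma \ref{lem:sparse}, $\cU$ from Proposition \ref{prop:model} with $\varepsilon=\eta$, and $\Theta$ from Lemma \ref{lem:theta}. Put $\Sigma_0=\bigcup_j\partial K_j$. With $Y=\T^d$, let $\cS$ consist of the stars for which there is $z\in M$ such that
\begin{equation}\label{eq:star1}
(v_i^{-1}y_i,z)\in\bar\Theta\quad\text{and}\quad(y_i',z)\in\bar\Theta\qquad\text{for all }i.
\end{equation}
Let $\cS_c$ consist of those for which $z$ can be taken in $\Sigma_0$. Both sets are compact. Any one entry determines $z$ and the other entries through finitely many smooth branches, and it lies in a wall if $z\in\Sigma_0$. So this is a star system.

Choose $\varphi\in\cU^k$ by Proposition \ref{prop:generic}, and set
\[
g_i=\Theta\varphi_iv_i\Theta^{-1}.
\]
Both $\varphi_i$ and $v_i$ are products of commutators of admissible diffeomorphisms. Thus $g_i\in[\cG,\cG]$, and $g_i$ is a product of sharp twists by Proposition \ref{prop:factor}.

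Let $W_\delta$ be the open $\delta$-neighbourhood of $\Sigma_0$ for a fixed metric. We claim that there is $\delta>0$ with the following property: if each $\psi_i\in\cD(M)$ moves points by less than $\delta$, then $h=g\psi$ satisfies
\begin{equation}\label{eq:count1}
\#\{w\in B_R:h_wx\in W_\delta\}\le dR+1\qquad\text{for a.e. }x.
\end{equation}
Otherwise, take counterexamples $(\psi,x)$ along a sequence $\delta\to0$, with the orbit of $x$ avoiding the exceptional null sets of the maps involved. Put
\[
z(w)=h_wx,\qquad y_i(w)=v_i\Theta^{-1}\psi_iz(w),\qquad y_i'(w)=\Theta^{-1}z(w).
\]
These points satisfy \eqref{eq:po}. Along a subsequence they converge for all $w\in B_R$, and the set counted in \eqref{eq:count1} is constant. The limits satisfy \eqref{eq:star1}. They form a pseudo-orbit with more than $dR+1$ contacts, which contradicts the choice of $\varphi$.

Fix such a $\delta$. If $\psi$ is close to the identity, Lemma \ref{lem:moser} c) gives $\psi_i'\in\cD(M)$, supported in a fixed compact subset of $M\setminus\Sigma_0$ and equal to $\psi_i$ outside $W_\delta$. Then $\chi_i=\Theta^{-1}\psi_i'\Theta$ is a smooth volume preserving diffeomorphism of $\T^d$, and $\chi_i\to\id$ as $\psi\to\id$. Moreover
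\[
\Theta^{-1}(g_i\psi_i')\Theta=(\varphi_i\,v_i\chi_iv_i^{-1})\,v_i,
\]
and the factor in parentheses on the right lies in $\cU$ for $\psi$ close to the identity. Hence $\kappa_r(g\psi')\le1+\eta$. By \eqref{eq:count1} and Lemma \ref{lem:sparse}, $\kappa_r(g\psi)\le(1+\eta)^2$.

\medskip\noindent\emph{Step 2. Let $g$ be $C$-stable and $g_1=atb$, where $a,b\in\cG$ and $t$ is a sharp twist. For every $\eta'>0$ there are a smooth twist $t'$ and $\varphi\in\cD(M)^k$ such that $(at'b,g_2,\dots,g_k)\varphi$ is $(1+\eta')C$-stable.}

Let $P$ be the box defining $t$. Let $Z\subset M\times M$ be the set of pairs of points lying on a common circle over $\partial P$. With $Y=M$, let $\cS$ consist of the stars such that
\[
y_1=\dots=y_k=:z,\qquad (y_i',z)\in\bar g_i\quad\text{for }i\ge2,
\]
and such that there are $u,u'\in M$ with
\[
(y_1',u)\in\bar b,\qquad(u,u')\in\bar t\cup Z,\qquad(u',z)\in\bar a.
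\]
Let $\cS_c$ consist of those for which one can take $(u,u')\in Z$. These sets are compact.

If $(u,u')\in\bar t$, any one entry determines the others through finitely many smooth branches. If $(u,u')\in Z$, any one entry determines $u$ or $u'$ in this way. That point lies in the wall over $\partial P$, so the entry lies in a wall. The other point of the pair is obtained by a rotation through an angle $\theta$, and then all entries are given by smooth branches. This proves (S1) and (S2).

Let $R=R(r,\eta')$. Apply Proposition \ref{prop:generic} on $B_{R+1}$, with $\varphi$ inside the neighbourhood given by the stability of $g$. For small $\delta$, let $t_\delta$ be a smooth twist in the same coordinates as $t$, and equal to $t$ outside the set $N_\delta$ of points over the $\delta$-neighbourhood of $\partial P$. For $\psi\in\cD(M)^k$, the tuple
\[
h=(at_\delta b,g_2,\dots,g_k)\varphi\psi
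\]
coincides with $g\varphi\psi$ outside $W=(b\varphi_1\psi_1)^{-1}(N_\delta)$. We claim that, for $\delta$ small and $\psi$ close to the identity,
\begin{equation}\label{eq:count2}
\#\{w\in B_R:h_wx\in W\}\le d(R+1)+1\qquad\text{for a.e. }x.
\end{equation}
Otherwise, take counterexamples with $\delta\to0$ and $\psi\to\id$, and put
\[
y_i(w)=h_wx,\qquad y_i'(w)=\varphi_i\psi_ih_{s_i^{-1}w}x.
\]
Limits of points of the graph of $t_\delta$ belong to $\bar t\cup Z$. Limits of those with first coordinate in $N_\delta$ belong to $Z$. So a subsequence converges to a pseudo-orbit on $B_{R+1}$ in which $s_1w$ is a contact for each $w$ counted in \eqref{eq:count2}. This contradicts the choice of $\varphi$.

Fix such a $\delta$ and let $t'=t_\delta$. For $\psi$ close to the identity we have $\kappa_r(g\varphi\psi)\le C$. Since $d(R+1)+1\le3dR$, Lemma \ref{lem:sparse} gives $\kappa_r(h)\le(1+\eta')C$.

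\medskip\noindent\emph{Step 3. Proof of i).}
Apply Step 1 with $(1+\eta)^2<1+\varepsilon$, and let $n$ be the total number of sharp twists in the resulting factorizations. Then choose $\eta'$ with $(1+\eta)^2(1+\eta')^n\le1+\varepsilon$. Step 2 applies to any entry of the tuple. Each application removes one sharp twist and introduces only factors in $\cD(M)$. After $n$ applications we have a $(1+\varepsilon)$-stable tuple in $\cD(M)^k$, which proves i).

\medskip\noindent\emph{Step 4. Proof of ii).}
Fix $x_0\in M$. For $w\ne1$ the set $\{h:h_wx_0\ne x_0\}$ is open. To see that it is dense, follow the path $x_0,x_1,\dots$ given by the reduced word $w$. Suppose that $x_j$ is the first point which repeats an earlier one. Precompose the letter applied at $x_{j-1}$ with a small volume preserving diffeomorphism supported near $x_{j-1}$, so that $x_j$ becomes a new point. The earlier steps are unchanged, because $x_0,\dots,x_{j-1}$ are distinct and the word is reduced. Repeating this proves density.

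So for a residual set of $h$ the stabilizer of $x_0$ is trivial. For such $h$ and any $R$, a small ball around $x_0$ has disjoint images under $B_R$. Let $f\in L^2_0$ be a unit vector supported in this ball. The map $\delta_w\mapsto\pi_h(w)f$ is isometric on $\ell^2(B_R)$. It intertwines $\lambda(p)$ and $\pi_h^0(p)$ on vectors supported in $B_{R-\deg p}$. Letting $R\to\infty$ proves ii).

For the last assertion, choose $h^{(n)}$ in this residual set and in the open set given by i) with $r=n$ and $\varepsilon=1/n$.
\end{proof}

\begin{corollary}\label{cor:m}
For every $\varepsilon>0$ there is a nonempty open set of $h\in\cD(M)^k$ such that
\[
2\sqrt{2k-1}\le\|A_h\|_{L^2_0(M^m)}\le2\sqrt{2k-1}+\varepsilon\qquad\text{for all }m\ge1.
\]
If $(w_n)$ is the simple random walk on $\F$, then for these $h$ and all $f,f'\in L^2_0(M)$,
\[
\mathbb E\,|\langle f\circ h_{w_n}^{-1},f'\rangle|^2\le\Big(\frac{2\sqrt{2k-1}+\varepsilon}{2k}\Big)^n\|f\|_{L^2}^2\|f'\|_{L^2}^2.
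\]
\end{corollary}

\begin{proof}
The space $L^2_0(M^m)$ is the orthogonal sum, over $1\le j\le m$, of the invariant spaces $L^2(M^{j-1})\otimes L^2_0(M)$ of functions of the first $j$ variables. Let $\sigma$ be the diagonal representation on $L^2(M^{j-1})$. On the $j$-th space $A_h=\pi_h^0(p)$, where $p=\sum_{|w|=1}\sigma(w)\otimes w$. By \eqref{eq:fell} and Kesten's theorem, $\|\lambda(p)\|=2\sqrt{2k-1}$. Theorem \ref{thm:main} with $r=1$ gives the upper bound, and the lower bound is \eqref{eq:AB}. Finally, the expectation equals $\langle(A_h/2k)^n(f\otimes\bar f),f'\otimes\bar f'\rangle$ in $L^2(M^2)$, where the bar denotes complex conjugation.
\end{proof}

\begin{remark}\label{rem:final}
\begin{itemize}
\item[i)] We recall the proof of \eqref{eq:AB}. Let $c_{2n}$ be the number of closed walks of length $2n$ at a vertex of the Cayley tree. For a set $E$ of positive measure, $\langle A_h^{2n}\mathbf 1_E,\mathbf 1_E\rangle\ge c_{2n}\mu(E)$. Subtracting the mean gives $\|A_h\|_{L^2_0}^{2n}\ge c_{2n}-(2k)^{2n}\mu(E)$. Let $\mu(E)\to0$ and then $n\to\infty$.

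\item[ii)] On $M=\T^d$, the maps in Theorem \ref{thm:main} i) can be generated by velocity fields with finitely many Fourier modes. It suffices to truncate the fields of Lemma \ref{lem:moser} d) and use openness.

\item[iii)] The radius $R$ in Lemma \ref{lem:sparse} tends to infinity as $\varepsilon\to0$, and the cuts are smoothed on thinner and thinner sets. We have no control on the derivatives of $h$ in this limit. For this reason the argument does not decide whether equality in \eqref{eq:AB} is attained on every manifold.
\end{itemize}
\end{remark}

\section{General position and factorization}\label{sec:geom}

It remains to prove the two propositions of Section \ref{sec:ps}.

\subsection{Proof of Proposition \ref{prop:generic}}

We use the following form of transversality. Let $\mathcal C$ be the closure of the commutator subgroup of $\cD(Y)$; it is a Polish group.

\begin{lemma}\label{lem:sard}
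Let $\Omega\subset\R^D$ be open. For $e=1,\dots,E$, let $u_e,u_e':\Omega\to Y$ be smooth and let $i(e)\in\{1,\dots,k\}$. Suppose that $D<dE$. Then, for $\varphi$ in a residual subset of $\mathcal C^k$, there is no $q\in\Omega$ such that the pairs $(i(e),u_e(q))$ are distinct and
\begin{equation}\label{eq:sard}
\varphi_{i(e)}\big(u_e(q)\big)=u_e'(q)\qquad\text{for all }e.
\end{equation}
\end{lemma}

\begin{proof}
We first note that $\mathcal C$ contains local translations. In a volume preserving coordinate ball, cutting off constant and linear divergence free fields gives compactly supported maps $\tau_x,a\in\cD(Y)$ with the following form near the centre: $\tau_x$ is the translation by a small vector $x$, and $a$ is the linear map $L=\mathrm{diag}(2,\dots,2,2^{1-d})$. The commutator $a\tau_xa^{-1}\tau_x^{-1}$ tends to $\id$ as $x\to0$. On a fixed smaller ball it is the translation by $(L-I)x$, and $L-I$ is invertible.

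The set of $q$ for which the pairs are distinct is a countable union of compact sets. Let $\Omega_1$ be one of them. The set of $\varphi$ for which \eqref{eq:sard} has a solution in $\Omega_1$ is closed, and we must show that it is nowhere dense. Fix $\varphi^0\in\mathcal C^k$. By compactness, it suffices to find for each $q_0\in\Omega_1$ a compact neighbourhood for which the corresponding closed set is nowhere dense near $\varphi^0$.

If \eqref{eq:sard} fails at $(\varphi^0,q_0)$, it fails nearby. Otherwise, the points $u_e'(q_0)$ with a given label are distinct, and we choose disjoint coordinate balls around them. For $\varphi$ near $\varphi^0$, compose each $\varphi_i$ on the left with local translations by small vectors $x_e$ in the balls with label $i$. For $q$ near $q_0$, the perturbed equations read
\[
x_e=u_e'(q)-\varphi_{i(e)}\big(u_e(q)\big),\qquad e=1,\dots,E.
\]
So they have a solution only if $(x_e)\in\R^{dE}$ lies in a smooth image of a subset of $\R^D$. This is a null set, because $D<dE$.
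\end{proof}

Consider a pseudo-orbit on $B_R$ with at least two contacts. Let $H$ be the smallest subtree containing the contacts; all its leaves are contacts. We will show that, for a residual set of $\varphi\in\mathcal C^k$,
\begin{equation}\label{eq:leaves}
H\text{ has at most }d\text{ leaves}.
\end{equation}
Every vertex of $H$ lies on the segment from the identity to some leaf. So \eqref{eq:leaves} implies that there are at most $dR+1$ contacts.

Different edges of $H$ may impose the same equation \eqref{eq:po}, so we identify them. Call two edges of $H$ \emph{equivalent} if they have the same label $i$ and the same point $y_i(w)$ at their source $w$. Let $E$ be the number of classes. Each class has two formal \emph{ends}: an outgoing one, carrying the point $y_i(w)$, and an incoming one, carrying $y_i'(s_iw)$.

A vertex of degree $j$ in $H$ meets $j$ distinct ends, since its edges differ in label or in direction. Join two ends if some vertex meets both, and call the resulting connected components \emph{clusters}. Let $V$ be their number. The clusters and the edge classes form a connected multigraph $H'$, and the natural map $H\to H'$ is injective on the half-edges at each vertex.

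We count the real parameters needed to describe, by smooth maps, the points carried by a cluster with $n$ ends.
\begin{itemize}
\item If $n=1$, the end is met by a leaf. By (S2) its point lies in a wall, so $d-1$ parameters suffice.
\item If $n\ge2$, start from a vertex of maximal degree $j\ge2$ in the cluster. By (S1) and (S2), its star is described by $d$ parameters. While some end is undescribed, there is a vertex meeting both a described end and an undescribed one. By (S1) and (S2), its star is a smooth function of the known entry and of at most one new parameter. So $d+n-j$ parameters suffice.
\end{itemize}
In both cases we need at most $d+n-2$ parameters, and at most $d+n-3$ if the cluster contains a vertex of degree at least $3$.

These parametrizations are compositions of charts, parametrizations of walls, and the maps $F_j,G_j$. They belong to a countable list which does not depend on $\varphi$. Let $D$ be the total number of parameters. Distinct edge classes have distinct pairs (label, outgoing point). Hence Lemma \ref{lem:sard} shows that, for a residual set of $\varphi$, every pseudo-orbit has
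\begin{equation}\label{eq:dim}
D\ge dE.
\end{equation}

If $H$ is a path, then \eqref{eq:leaves} holds because $d\ge2$. Otherwise $H$ has a vertex of degree at least $3$. There are $2E$ ends in all, so
\[
dE\le D\le(d-2)V+2E-1,\qquad\text{whence}\qquad(d-2)(V-E)\ge1.
\]
This forces $V>E$, and so the connected multigraph $H'$ is a tree. The map $H\to H'$ sends paths without backtracking to paths without backtracking, and is therefore injective. Thus each cluster comes from a single vertex of $H$. If $H$ has $\ell$ leaves, the count above now gives $D\le dV-\ell$, while $E=V-1$. By \eqref{eq:dim}, $\ell\le d$. This proves \eqref{eq:leaves}.

The set of $\varphi\in\mathcal C^k$ for which all pseudo-orbits on $B_R$ have at most $dR+1$ contacts is therefore dense. It is also open, because $\cS$ and $\cS_c$ are compact. Products of commutators are dense in $\mathcal C$, so this set contains tuples of such products arbitrarily close to the identity.\qed

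\subsection{Proof of Proposition \ref{prop:factor}}

Let $\cT\subset\cG$ be the set of finite products of sharp twists. It is a group, and it is invariant under conjugation by volume preserving diffeomorphisms.

Let $A$ be an elementary set and $\iota_1,\dots,\iota_n:A\to M$ piecewise smooth maps with disjoint images. For a permutation $\sigma$, let $\sigma_A\in\cG$ send $\iota_j(x)$ to $\iota_{\sigma(j)}(x)$ and fix all other points. If $\sigma$ is a cycle of length three, we call $\sigma_A$ a \emph{three-cycle}. The three-cycles generate a normal subgroup $\cA$ of $\cG$. We prove that $[\cG,\cG]\subset\cA\subset\cT$.

By a \emph{smooth copy} of a cube $K$ we mean an admissible embedding into $M$ of a neighbourhood of $K$. Smooth copies are called disjoint if the closed images of $K$ are disjoint.

\medskip\noindent\emph{Step 1. There is $\mu_0>0$ such that, for five disjoint smooth copies of a cube $K$ of volume less than $\mu_0$, we have $\sigma_K\in\cT$ for every $\sigma$ in the alternating group $\Alt_5$.}

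Consider the planar annuli $\{1\le|x|\le1+\eta\}$ and $\{1\le|x-(1,0)|\le1+\eta\}$, with $\eta$ small and fixed. Multiply them by $[0,1]^{d-2}$. Let $a$ and $b$ be the sharp twists which turn these two sets through the angle $\pi$.

The intersection $I$ of the two sets consists of two cubes of equal volume, lying over neighbourhoods of $(1/2,\pm\sqrt3/2)$. The set $aI$ misses the support of $b$, and $bI$ misses that of $a$. For $x\in I$, the maps $a$ and $b$ therefore act on $\{x,ax,bx\}$ as two different transpositions. Outside $I\cup aI\cup bI$ they are involutions with disjoint supports. So $(ab)^2$ is the product of two three-cycles, acting by Euclidean motions on six disjoint cubes.

Rescale this picture so that the cubes have the volume of $K$. If $\mu_0$ is small, it fits in a volume preserving chart of $M$. By Lemma \ref{lem:moser} a) and b), we can conjugate it to obtain $((123)(456))_K\in\cT$ for any six disjoint smooth copies of $K$.

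Given five copies, we can add six more, disjoint from them and from each other. Indeed, for small $\mu_0$ a chart contains eleven disjoint copies, and Lemma \ref{lem:moser} b) moves five of these to the given ones. If $\sigma,\tau\in\Alt_5$ are cycles of length three, then $(\sigma\,(6\,7\,8))_K$ and $(\tau\,(9\,10\,11))_K$ belong to $\cT$. Their commutator is $[\sigma,\tau]_K$. The elements $[\sigma,\tau]$ generate a nontrivial normal subgroup of the simple group $\Alt_5$, and the claim follows.

\medskip\noindent\emph{Step 2. In the same situation, $\sigma_A\in\cT$ for all $\sigma\in\Alt_5$ and all elementary $A\subset K$.}

The five copies remain disjoint on a neighbourhood $U$ of $K$. Consider the elementary sets $A$, relatively compact in $U$, such that $\sigma_A\in\cT$ for all $\sigma\in\Alt_5$. By Step 1, this family contains all cubes in $U$ of volume less than $\mu_0$. It is closed under intersections and differences, because $\Alt_5$ is perfect and
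\[
[\sigma_A,\tau_{A'}]=[\sigma,\tau]_{A\cap A'},\qquad\sigma_{A\setminus A'}=\sigma_A\,(\sigma_{A\cap A'})^{-1}.
\]
It is also closed under disjoint unions. After subdividing the cubes which define an elementary subset of $K$, that subset is obtained by these operations from small cubes in $U$.

\medskip\noindent\emph{Step 3. $\cA\subset\cT$.}

Consider a three-cycle $(123)_A$. By partitioning $A$, we may suppose that $A$ lies in a very small cube $K$ and that $\iota_1,\iota_2,\iota_3$ extend to smooth copies of $K$. These copies may overlap, although the images of $A$ do not. Choose four further smooth copies $\iota_4,\dots,\iota_7$, disjoint from each other and from the first three. For $j=1,2,3$, Step 2 applied to the copies $j,4,5,6,7$ gives $(j\,4\,5)_A\in\cT$. These three cycles generate $\Alt_5$, so $(123)_A\in\cT$.

\medskip\noindent\emph{Step 4. $[\cG,\cG]\subset\cA$.}

If $A,A'$ are elementary and $\mu(A)<\mu(A')$, there is a piecewise smooth map from $A$ into $A'$. To see this, transfer both sets to $\T^d$ by Lemma \ref{lem:theta}. They are Jordan measurable, so a fine dyadic grid has fewer cells meeting $A$ than cells inside $A'$. Translate the former to the latter.

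Fix an elementary set $B$ with $\mu(B)=1/4$. We show that every $g\in\cG$ is congruent modulo $\cA$ to an element supported in $B$. Partition $M\setminus B$ into elementary sets $A_1,\dots,A_n$ of measure less than $1/16$. Suppose that $g$ is the identity on $A_1,\dots,A_{j-1}$. Then $A_j$, $gA_j$ and $B$ are disjoint from these sets.

Choose piecewise smooth maps $\iota,\iota':A_j\to B\setminus gA_j$ with disjoint images. One three-cycle acts by $gx\mapsto\iota x\mapsto\iota'x\mapsto gx$ for $x\in A_j$. Another acts by $\iota x\mapsto x\mapsto\iota'x\mapsto\iota x$. Applying them in this order after $g$ gives a map which is the identity on $A_1,\dots,A_j$. The assertion follows by induction.

Finally, let $f,g$ be supported in $B$. There are two disjoint piecewise smooth images of $B$ in $M\setminus B$, so some three-cycle $c$ satisfies $cB\cap B=\emptyset$. Modulo $\cA$, the element $f$ equals $cfc^{-1}$, which commutes with $g$. Hence $\cG/\cA$ is abelian.\qed

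\section{The circle}\label{sec:one}

The assumption $d\ge2$ cannot be removed. If $d=1$, parametrize $M$ by $\R/\Z$ so that $\mu$ is Lebesgue measure. Every volume preserving diffeomorphism then has the form $h_i(x)=\pm x+\alpha_i$. By Dirichlet's theorem there are positive integers $n$ for which all the $n\alpha_i$ are arbitrarily close to integers. For such $n$, the mean zero function $\cos(2\pi nx)$ is almost invariant under every $h_i$. Therefore
\[
\|A_h\|_{L^2_0}=2k
\]
for every tuple. Together with Corollary \ref{cor:m}, this determines, for $k\ge2$, the infimum of $\|A_h\|_{L^2_0}$ over smooth volume preserving $k$-tuples on every closed connected manifold of positive dimension. It equals $2k$ on the circle and $2\sqrt{2k-1}$ on all the others.

\end{document}
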